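\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{\textnormal{(\theenumi)}}

\newcommand\cs{\ensuremath{C^{*}}}
\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\C{\mathbf{C}}
\newcommand\K{\mathcal{K}}
\newcommand\PP{\mathscr{P}}
\newcommand\LL{\mathscr{L}}
\newcommand\NN{\mathscr{N}}
\newcommand\go{G^{(0)}}
\newcommand\set[1]{\{\,#1\,\}}
\newcommand\gen[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[AF-Embeddability of Groupoid Algebras]{AF-Embeddability of
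  Groupoid \cs-Algebras Arising from Cantor Systems, Partial Semigroup
  Actions and Higher Rank Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $G$ be an ample groupoid with a continuous cocycle $c:G\to Q$
  whose kernel is an increasing union of compact open subgroupoids.
  Suppose that $Q$ is amenable and that its finitely generated
  subgroups have finite asymptotic dimension.  We prove that $\cs(G)$
  embeds in an AF-algebra if and only if it is stably finite.  Neither
  minimality nor the existence of a faithful trace is assumed.

  It follows that Pimsner's embedding theorem extends to all actions
  of $\Z^{d}$ on zero-dimensional spaces, which settles the
  zero-dimensional case of a problem of Voiculescu.  It also follows
  that the question of Blackadar and Kirchberg has a positive answer
  for the algebra of every finitely aligned higher rank graph.
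\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

One would often like to know whether a \cs-algebra built from
dynamical data can be embedded in an AF-algebra.  Such an embedding
makes the algebra quasidiagonal, and a quasidiagonal algebra is stably
finite.  Stable finiteness is by far the easiest of the three
properties to test, since its failure is witnessed by a single
projection.  Blackadar and Kirchberg asked whether it already implies
quasidiagonality for separable nuclear algebras \cite{BK}.

The algebras that concern us here are the crossed products
$C(X)\rtimes\Z^{d}$ and the algebras of higher rank graphs.  In rank
one the three properties are known to coincide.  This is due to
Pimsner for $C(X)\rtimes\Z$ \cite{Pim}, to Brown for crossed products
of AF-algebras by $\Z$ \cite{Bro}, and to Schafhauser for directed
graphs \cite{Sch15}.  Voiculescu posed the problem of extending
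Pimsner's theorem to $\Z^{2}$ \cite{Voi}.  Most of the progress since
then has rested on traces.  Lin showed that $C(X)\rtimes\Z^{d}$ embeds
in a unital simple AF-algebra exactly when $X$ has an invariant
probability measure of full support \cite{Lin}.  Following the work of
Tikuisis, White and Winter \cite{TWW}, Schafhauser proved that a
separable nuclear algebra which satisfies the UCT and has a faithful
tracial state is AF-embeddable \cite{Sch20}.  These theorems dispose
of minimal systems and of cofinal $k$-graphs, because there stable
finiteness produces a faithful trace \cite{CHS,RS}.  At the other
extreme, Gabe has treated traceless algebras \cite{Gab}.  There are
also results for certain extensions \cite{Spi,BrD}, and for the weaker
MF property when the acting group is free \cite{Rai}.  Other
regularity properties of non-simple graph and $k$-graph algebras have
been studied recently in \cite{aHW,Pas}.  As far as we know, the
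embedding problem has remained open for general actions of $\Z^{2}$ on
the Cantor set and for general $2$-graphs.

A simple example shows why tracial states cannot decide the matter.
Let $\Z$ act by translation on its one-point and on its two-point
compactification.  In both cases every invariant probability measure
lives at infinity.  Yet the first crossed product is AF-embeddable,
while the second contains a proper isometry.  A solution must
therefore keep track of open sets that all these measures ignore.

Our main result is Theorem~\ref{thm-cocycle}.  Call a countable group
$Q$ \emph{admissible} if it is amenable and each of its finitely
generated subgroups has finite asymptotic dimension.  Countable
abelian groups and virtually polycyclic groups are admissible
\cite{BeD}.  Suppose that an ample groupoid $G$ has a continuous
cocycle into an admissible group, with kernel an increasing union of
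compact open subgroupoids.  Then $\cs(G)$ is AF-embeddable whenever it
is stably finite.  For commuting homeomorphisms $T_{1},\dots,T_{d}$ of
the Cantor set, this says that $C(X)\rtimes\Z^{d}$ is AF-embeddable
unless there are $f_{i}\in C(X,\Z)$ for which
$\sum_{i}(f_{i}-f_{i}\circ T_{i})$ is nonnegative and not zero.  For
$k$-graphs, it removes the cofinality hypothesis from the matrix
criterion of Clark, an Huef and Sims \cite{CHS}.

The strategy comes from Renault and Williams \cite{RW}.  They deduce
the amenability of $G$ from that of the kernel of $c$ by covering the
skew product $G(c)$ with translates of a piece equivalent to the
kernel.  For a directed semigroup action, they then exhaust the kernel
by proper equivalence relations.  We carry out both steps in the
topological category, with local finiteness in place of amenability.
This shows that $\cs(G)$ is stably isomorphic to $A\rtimes Q$, where
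$A$ is an AF-algebra and $Q$ preserves a dense union of
finite-dimensional subalgebras.

It remains to embed such a crossed product.  As in \cite{Spi,Bro}, we
first embed $A$ in an AF-algebra whose unitaries implement each
automorphism on each finite-dimensional subalgebra.  These unitaries
need not satisfy the relations of $Q$, and we repair this by
obstruction theory.  The obstructions are Chern numbers.  We make them
vanish by requiring the Chern form to have integral zero over every
simplex, which is possible after tensoring with an AF-algebra whose
$K_{0}$-group contains enough real numbers.  The resulting estimates
depend only on the dimension of the simplex and not on the sizes of
the projections involved.  This is why no faithful trace on $A$ is
needed.  Several ingredients have precedents: obstruction theory for
group actions in \cite{IM}, the use of product algebras to get uniform
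estimates in \cite{DE}, secondary invariants of flat bundles in
\cite{ChS}, and almost equivariant maps into simplicial complexes in
\cite{GWY}.

Throughout, AF-algebras are separable, tensor products are minimal,
and an algebra is called stably finite if its unitization is.  In such
an algebra a nonzero projection has a nonzero class in $K_{0}$.
Groupoids are second countable, Hausdorff and ample; that is, \'etale
with totally disconnected unit space.  Section~\ref{sec:proj} contains
the extension result for families of projections.  We prove the
embedding theorem for crossed products in Section~\ref{sec:cp} and
transfer it to groupoids in Section~\ref{sec:cocycles}.
Sections~\ref{sec:semigroup} and~\ref{sec:graphs} treat semigroup
actions and higher rank graphs.

\section{Families of Projections}
\label{sec:proj}

We shall have to extend infinitely many projection-valued maps from
the boundary of a simplex to its interior, with a common bound on
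their derivatives.  We obtain the bound by regarding them as a single
map into a product algebra.

\begin{definition}
  \label{def-coeff}
  A \emph{coefficient algebra} is a unital AF-algebra $W$ whose
  ordered $K_{0}$-group is a countable $\Q$-subspace of $\R$, with the
  usual order and with $[1_{W}]=1$.
\end{definition}

We use the following consequences of the classification of AF-algebras
\cite{EHS}, \cite[Chapter~IV]{Dav}.  Every countable $\Q$-subspace of
$\R$ containing $1$ occurs.  A coefficient algebra $W$ has a unique
tracial state, and this trace determines equivalence and comparison of
projections in matrix algebras over $W$.  The algebra $W\otimes M_{n}$
is a coefficient algebra with the same group.  Finally, $W$ embeds
unitally in a coefficient algebra whose group contains any prescribed
countable set of reals.  To \emph{enlarge} $W$ is to replace it by a
coefficient algebra that contains it unitally.

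Fix a countable family $(D_{\lambda})$ of full matrix algebras, and
let
\begin{equation}
  \label{eq-prod}
  \PP=\prod_{\lambda}D_{\lambda}\otimes W
\end{equation}
be the algebra of bounded families.  Let $\tau_{\lambda}$ be the
tracial state of the $\lambda$th factor.  We view it as a trace on
$\PP$ and extend it without normalization to $M_{r}(\PP)$.  We regard
$M_{r}(\PP)$ as the upper left corner of $M_{r+1}(\PP)$.

\begin{lemma}
  \label{lem-k}
  We have $K_{1}(\PP)=0$, and the traces $\tau_{\lambda}$ separate the
  elements of $K_{0}(\PP)$.
\end{lemma}

\begin{proof}
  A unitary in an AF-algebra is within distance $1$ of the exponential
  of a skew-adjoint element of norm at most $\pi$.  Applying this in
  each coordinate, we see that every unitary in $M_{r}(\PP)$ is within
  distance $1$ of an exponential.  Hence it is homotopic to the
  identity.  Two projections in $M_{r}(\PP)$ with the same traces are
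  equivalent in each coordinate, and therefore equivalent.
\end{proof}

Let $\Delta^{j}$ be the standard $j$-simplex.  Smoothness of a map
from $\Delta^{j}$ into $M_{r}(\PP)$ always refers to the norm of
$M_{r}(\PP)$.  An integral over $\partial\Delta^{1}$ is the difference
of the values at the two endpoints.

\begin{prop}
  \label{prop-extend}
  Let $j\ge1$.  Let $q:\partial\Delta^{j}\to M_{r}(\PP)$ be a
  continuous map which is smooth on each face and whose values are
  full projections.  If $j$ is odd, assume that
  \begin{equation}
    \label{eq-hyp}
    \int_{\partial\Delta^{j}}\tau_{\lambda}\bigl(q\,(dq)^{j-1}\bigr)=0
    \quad\text{for all $\lambda$.}
  \end{equation}
  Then, after enlarging $W$ and $r$, the map $q$ extends to a smooth
  projection-valued map on $\Delta^{j}$.  If $j$ is even, the
  extension can be chosen so that
  \begin{equation}
    \label{eq-norm}
    \int_{\Delta^{j}}\tau_{\lambda}\bigl(q\,(dq)^{j}\bigr)=0
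    \quad\text{for all $\lambda$.}
  \end{equation}
\end{prop}

\begin{proof}
  Write $S=\partial\Delta^{j}$, and let $\chi$ be the characteristic
  function of $(1/2,\infty)$.  We first note that $q$ has a smooth
  self-adjoint extension $h$ to $\Delta^{j}$.  Near a point of $S$,
  choose affine coordinates in which $\Delta^{j}$ is given by
  $t_{1},\dots,t_{m}\ge0$.  Let $P_{J}$ be the map that sets the
  coordinates in $J\subset\{1,\dots,m\}$ to zero.  Then
  $\sum_{J\ne\emptyset}(-1)^{|J|+1}q\circ P_{J}$ is a local extension,
  and we patch with a partition of unity.  Near $S$, the map $\chi(h)$
  is a smooth projection-valued extension of $q$.  For odd $j$ the
  form in \eqref{eq-hyp} is closed, so by Stokes' theorem the integral
  may be taken over a smooth sphere close to $S$.

  Let $p_{0}$ be the value of $q$ at a base point.  We claim that
  $[q]=[p_{0}]$ in $K_{0}(C(S,\PP))$.  By Bott periodicity, the
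  difference lies in a summand isomorphic to $K_{j-1}(\PP)$.  This
  group is zero if $j$ is even.  If $j$ is odd, the difference is the
  product of the Bott class of $S$ with some $\kappa\in K_{0}(\PP)$.
  The integral in \eqref{eq-hyp} defines a homomorphism on
  $K_{0}(C(S,\PP))$; it is the pairing with a cyclic cocycle
  \cite{Con}.  Its value on such a product is $\tau_{\lambda}(\kappa)$
  times its value on the scalar Bott class, and the latter is not
  zero.  Thus $\kappa=0$ by \eqref{eq-hyp} and Lemma~\ref{lem-k}.

  Let $x$ and $y$ be the Murray--von Neumann classes of $q$ and
  $p_{0}$ over $C(S,\PP)$.  By the claim, $x+z=y+z$ for some class
  $z$.  Both projections are full, since each irreducible
  representation of $C(S,\PP)$ factors through a point of $S$.  So for
  some $l$, the class $z$ is a summand of both $lx$ and $ly$.  Hence
  $x+lx=y+lx$ and $x+ly=y+ly$.  Applying each identity $l$ times gives
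  \begin{equation*}
    2lx=lx+ly=2ly.
  \end{equation*}
  Thus $q$ is equivalent to $p_{0}$ once $W$ is enlarged to
  $W\otimes M_{2l}$.  After doubling $r$, it is homotopic to a
  constant projection $p$.  It therefore has a continuous
  projection-valued extension $\tilde q$ to $\Delta^{j}$ which equals
  $p$ near a closed ball $D$ in the interior.  As $\tilde q-h$
  vanishes on $S$, we can approximate $\tilde q$ uniformly by a smooth
  self-adjoint map that equals $q$ on $S$ and $p$ on $D$.  Applying
  $\chi$, we get a smooth projection-valued extension, still denoted
  by $q$, which equals $p$ on $D$.

  Now suppose that $j$ is even, and put
  \begin{equation*}
    b_{\lambda}=(\sqrt{-1})^{j/2}\int_{\Delta^{j}}
    \tau_{\lambda}\bigl(q\,(dq)^{j}\bigr).
  \end{equation*}
  These numbers are real, because $q(dq)^{j}$ is a power of the
  skew-adjoint curvature form $q(dq)^{2}$.  The derivatives of $q$ are
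  bounded in norm, and
  $|\tau_{\lambda}(qa)|\le\|a\|\,\tau_{\lambda}(q)$ for all $a$.  Hence
  there is a constant $L>0$ such that
  $|b_{\lambda}|\le L\tau_{\lambda}(p)$ for all $\lambda$.

  The Bott bundle on $S^{j}$ gives a smooth projection-valued map
  $\xi:D\to M_{n}(\C)$ which equals a constant $\xi_{0}$ near
  $\partial D$ and for which
  \begin{equation*}
    I(\xi)=(\sqrt{-1})^{j/2}\int_{D}
    \operatorname{Tr}\bigl(\xi\,(d\xi)^{j}\bigr)\ne0.
  \end{equation*}
  Let $\rho$ be the rank of $\xi_{0}$.  By placing many small copies
  of $\xi$, or of its mirror image, side by side, we obtain maps
  $\xi^{\pm}$ with the same $n$ and $\xi_{0}$ such that
  $I(\xi^{\pm})=\pm I_{0}$ for some $I_{0}\ge\rho L$.

  Enlarge $W$ so that its group contains all the numbers
  $t_{\lambda}=|b_{\lambda}|/I_{0}$.  We have
  $\rho t_{\lambda}\le\tau_{\lambda}(p)\le r$.  So after replacing $r$
  by $(n+1)r$, there are homomorphisms
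  $\iota_{\lambda}:M_{n}(\C)\to M_{r}(D_{\lambda}\otimes W)$ such that
  \begin{equation*}
    \tau_{\lambda}\circ\iota_{\lambda}=t_{\lambda}\operatorname{Tr},
    \qquad \iota_{\lambda}(\xi_{0})\le p_{\lambda},
    \qquad \iota_{\lambda}(1-\xi_{0})\,p_{\lambda}=0.
  \end{equation*}
  On $D$, replace the $\lambda$th coordinate of $q$ by
  $p_{\lambda}-\iota_{\lambda}(\xi_{0})+\iota_{\lambda}(\xi^{\pm})$,
  using $\xi^{-}$ if $b_{\lambda}\ge0$ and $\xi^{+}$ otherwise.  Only
  two scalar maps are involved, so the result is again a smooth map
  into $M_{r}(\PP)$.  The change adds
  $t_{\lambda}I(\xi^{\pm})=-b_{\lambda}$ to $b_{\lambda}$.  This gives
  \eqref{eq-norm}.
\end{proof}

\section{Crossed Products}
\label{sec:cp}

\begin{definition}
  An action $\alpha$ of $Q$ on an AF-algebra $A$ is
  \emph{ultramatricial} if there are finite-dimensional subalgebras
  $A_{1}\subset A_{2}\subset\cdots$ whose union $A_{\infty}$ is dense
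  and $\alpha$-invariant.
\end{definition}

The individual $A_{i}$ need not be invariant.  We write $H_{\alpha}$
for the subgroup of $K_{0}(A)$ generated by the elements
$x-(\alpha_{t})_{*}x$ with $x\in K_{0}(A)$ and $t\in Q$.

\begin{thm}
  \label{thm-cp}
  Let $\alpha$ be an ultramatricial action of an admissible group $Q$
  on an AF-algebra $A$.  The following are equivalent.
  \begin{enumerate}
  \item $A\rtimes_{\alpha}Q$ is AF-embeddable.
  \item $A\rtimes_{\alpha}Q$ is quasidiagonal.
  \item $A\rtimes_{\alpha}Q$ is stably finite.
  \item $H_{\alpha}\cap K_{0}(A)^{+}=\{0\}$.
  \end{enumerate}
\end{thm}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) hold for all
\cs-algebras.  Since $H_{\alpha}$ maps to zero in
$K_{0}(A\rtimes_{\alpha}Q)$, (c) implies (d).  So we assume (d) and
work towards (a).  Adjoining a unit to $A$ does not change
$H_{\alpha}$.  It preserves (d), because a projection over the
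unitization whose class lies in $K_{0}(A)$ is a projection over $A$.
We may therefore assume that $A$ is unital and that $1\in A_{1}$.

The first step is the one used in \cite{Spi,Bro}.

\begin{lemma}
  \label{lem-B}
  There is a unital AF-algebra $B$, with a dense increasing union
  $B_{\infty}$ of finite-dimensional subalgebras, and a unital
  embedding $A\subset B$ such that $A_{\infty}\subset B_{\infty}$ and
  $H_{\alpha}$ maps to zero in $K_{0}(B)$.
\end{lemma}

\begin{proof}
  Let $\Gamma=(K_{0}(A)/H_{\alpha})\otimes\Q$.  By (d), no nonzero
  element of $K_{0}(A)^{+}$ maps to zero in $\Gamma$.  Hence the
  rational cone generated by the image of $K_{0}(A)^{+}$ meets its
  negative only in $0$.  By Zorn's lemma it is contained in the
  positive cone of a total order on $\Gamma$.  A countable totally
  ordered abelian group is a dimension group \cite{EHS}, and the image
  of $[1]$ is an order unit.  Let $B$ be the corresponding unital
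  AF-algebra.  The positive unital map $K_{0}(A)\to\Gamma$ lifts, one
  $A_{i}$ at a time, to a unital homomorphism
  $A_{\infty}\to B_{\infty}$.  It kills no nonzero projection, so it
  is isometric.
\end{proof}

We next describe the space over which we do obstruction theory.  Let
$V=\{1,2,\dots\}\times Q$, with the action $t(i,s)=(i,ts)$.  We call
$i$ the \emph{color} of the vertex $(i,s)$.  A \emph{simplex} is a
nonempty finite subset of $V$ whose elements have distinct colors.
Let $E$ be the set of probability vectors on $V$ whose support is a
simplex, with the $\ell^{1}$-metric.  This is Milnor's infinite join
of copies of $Q$.  Let $E^{(k)}$ consist of the vectors with at most
$k+1$ nonzero entries.  For a simplex $\sigma$, put
\begin{equation*}
  A_{\sigma}=\bigcap_{(i,s)\in\sigma}\alpha_{s}(A_{i}).
\end{equation*}
This is a finite-dimensional unital subalgebra of $A_{\infty}$.  It
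decreases as $\sigma$ grows, and $A_{t\sigma}=\alpha_{t}(A_{\sigma})$.

Let $e_{vw}$ be the matrix units on $\ell^{2}(V)$.  Define multipliers
of $\K(\ell^{2}(V))\otimes B$ by
\begin{equation*}
  \Phi(a)=\sum_{v=(i,s)\in V}e_{vv}\otimes\alpha_{s}^{-1}(a)
  \quad\text{and}\quad
  U_{t}=\sum_{v\in V}e_{tv,v}\otimes1.
\end{equation*}
Then $U_{t}\Phi(a)U_{t}^{*}=\Phi(\alpha_{t}(a))$.  We use the same
symbols after tensoring with further algebras.  The heart of the proof
is the next proposition.

\begin{prop}
  \label{prop-key}
  There is a unital AF-algebra $W$, a map $q$ from $E$ to the
  projections of
  \begin{equation*}
    \LL=\K(\ell^{2}(V))\otimes B\otimes W\otimes\K,
  \end{equation*}
  and constants $L_{k}\ge1$ with the following properties.
  \begin{enumerate}
  \item $q(tx)=U_{t}q(x)U_{t}^{*}$ for all $t\in Q$ and $x\in E$.
  \item $\|q(x)-q(y)\|\le L_{k}\|x-y\|_{1}$ for all $x,y\in E^{(k)}$.
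  \item If $a\in A_{\supp x}$, then $q(x)$ commutes with $\Phi(a)$ and
    $\|q(x)\Phi(a)\|=\|a\|$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Let $v=(i,s)$ and $w=(i',s')$ with $i<i'$.  By Lemma~\ref{lem-B},
  the unital homomorphisms $\alpha_{s}^{-1}$ and $\alpha_{s'}^{-1}$
  from $A_{\{v,w\}}$ to $B_{\infty}$ agree on $K_{0}$.  So there is a
  unitary $g_{vw}\in B_{\infty}$ such that
  \begin{equation*}
    g_{vw}\,\alpha_{s'}^{-1}(a)\,g_{vw}^{*}=\alpha_{s}^{-1}(a)
    \quad\text{for all $a\in A_{\{v,w\}}$.}
  \end{equation*}
  This condition is unchanged when $v$ and $w$ are translated by the
  same element of $Q$.  We may thus arrange that $g_{tv,tw}=g_{vw}$.
  Note that $e_{vw}\otimes g_{vw}$ commutes with $\Phi(A_{\{v,w\}})$.

  For a simplex $\sigma$, let $C_{\sigma}$ be the $*$-algebra
  generated by the elements $e_{vv}\otimes1$ and
  $e_{vw}\otimes g_{vw}$ with $v,w\in\sigma$.  It is a finitely
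  generated subalgebra of a matrix algebra over $B_{\infty}$, so it is
  finite-dimensional.  It commutes with $\Phi(A_{\sigma})$, and it
  contains $C_{\sigma'}$ for every face $\sigma'$ of $\sigma$.  Its
  unit is the sum of the projections $e_{vv}\otimes1$ for
  $v\in\sigma$, and these are mutually equivalent in $C_{\sigma}$.

  Suppose that $\sigma$ has $j+1$ vertices, and order them by color.
  This identifies the set of points of $E$ supported in $\sigma$ with
  $\Delta^{j}$, and $C_{\sigma}$ with a subalgebra of
  $M_{j+1}(B_{\infty})$.  That subalgebra depends only on the
  $Q$-orbit of $\sigma$.  Let $\Sigma_{j}$ be the countable set of
  these orbits.  For a coefficient algebra $W$, put
  \begin{equation*}
    \PP_{j}=\prod_{\sigma\in\Sigma_{j}}C_{\sigma}\otimes W.
  \end{equation*}
  Splitting each $C_{\sigma}$ into simple summands puts $\PP_{j}$ in
  the form \eqref{eq-prod}.  For $0\le l\le j$, inclusion of the $l$th
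  face gives a homomorphism $\delta_{l}:\PP_{j-1}\to\PP_{j}$.

  We construct smooth projection-valued maps
  $q_{j}:\Delta^{j}\to M_{r}(\PP_{j})$ by induction, enlarging $W$ and
  $r$ at each step.  We require that $q_{0}$ be the unit of $\PP_{0}$,
  that $q_{j}$ restrict to $\delta_{l}\circ q_{j-1}$ on the $l$th
  face, and that $q_{j}$ satisfy \eqref{eq-norm} when $j\ge2$ is even.
  Enlarging $W$ does not disturb these conditions, since coefficient
  algebras have unique tracial states.

  Suppose that $q_{0},\dots,q_{j-1}$ have been defined.  The maps
  $\delta_{l}\circ q_{j-1}$ agree on the intersections of the faces,
  and so define a map on $\partial\Delta^{j}$.  Each of its values is
  homotopic to its value at a vertex.  The values at the $j+1$
  vertices are mutually equivalent in $\PP_{j}$ and sum to $1$.  Hence
  all the values are full, and \eqref{eq-hyp} holds if $j=1$.  If
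  $j\ge3$ is odd, the integral in \eqref{eq-hyp} equals
  \begin{equation*}
    \sum_{l=0}^{j}(-1)^{l}\int_{\Delta^{j-1}}
    (\tau_{\lambda}\circ\delta_{l})
    \bigl(q_{j-1}(dq_{j-1})^{j-1}\bigr).
  \end{equation*}
  Each $\tau_{\lambda}\circ\delta_{l}$ is a trace on a single factor
  $C_{\sigma'}\otimes W$ of $\PP_{j-1}$.  It is thus a finite linear
  combination of the traces attached to the simple summands of
  $C_{\sigma'}$.  So every term vanishes by \eqref{eq-norm} for
  $q_{j-1}$.  Proposition~\ref{prop-extend} now provides $q_{j}$.

  Let $W$ be the inductive limit of the coefficient algebras that were
  used, and regard all the $M_{r}$ as corners of $\K$.  If $x$ is
  supported in a $j$-simplex $\sigma$, let $q(x)$ be the coordinate of
  $q_{j}(x)$ at the orbit of $\sigma$, viewed in
  $C_{\sigma}\otimes W\otimes\K\subset\LL$.  This is well defined by
  the condition on faces, and (a) holds by construction.

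  Take $\sigma=\supp x$ and $v=(i,s)\in\sigma$.  Then $q(x)$ is
  homotopic, and hence equivalent, in $C_{\sigma}\otimes W\otimes\K$
  to $e_{vv}\otimes1\otimes1\otimes e_{11}$.  That algebra commutes
  with $\Phi(A_{\sigma})$.  So for $a\in A_{\sigma}$ we get
  $\|q(x)\Phi(a)\|=\|\alpha_{s}^{-1}(a)\|=\|a\|$.  This proves (c).

  Each $q_{j}$ is Lipschitz.  Hence there is a single $L\ge1$ such
  that $q$ is $L$-Lipschitz on every simplex of dimension at most $k$.
  Let $x,y\in E^{(k)}$.  If their supports are disjoint, then
  $\|x-y\|_{1}=2$ and there is nothing to prove.  Otherwise, let $z$
  be the normalization of the pointwise minimum of $x$ and $y$.  Then
  $z$ is supported in both $\supp x$ and $\supp y$, and its distance
  from each of $x$ and $y$ is at most $\|x-y\|_{1}$.  So (b) holds
  with $L_{k}=2L$.
\end{proof}

The hypotheses on $Q$ enter through the following lemma.

\begin{lemma}
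  \label{lem-Z}
  For $n\ge1$, let $F_{n}\subset Q$ be finite, let $k_{n}$ be the
  asymptotic dimension of the subgroup generated by $F_{n}$, and let
  $\epsilon_{n}>0$.  Then there is a nonempty compact metrizable
  $Q$-space $Z$ such that $C(Z)\rtimes Q$ is AF-embeddable, together
  with finite sets $S_{n}\subset Q$ and continuous maps
  $\mu_{n}:Z\to E$ such that
  \begin{equation}
    \label{eq-mu}
    \supp\mu_{n}(z)\subset\{1,\dots,k_{n}+1\}\times S_{n}
    \quad\text{and}\quad
    \|\mu_{n}(tz)-t\mu_{n}(z)\|_{1}\le\epsilon_{n}
  \end{equation}
  for all $z\in Z$ and $t\in F_{n}$.
\end{lemma}

\begin{proof}
  Fix $n$.  We first construct a map $\nu_{n}:Q\to E$ satisfying
  \eqref{eq-mu}, with $Q$ acting on itself by left translation.  Join
  $y\in Q$ to $ty$ for each $t\in F_{n}$.  Every component of this
  graph is a Cayley graph of the subgroup generated by $F_{n}$.  So
  for any $R>0$ we can cover $Q$ by nonempty sets of uniformly bounded
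  diameter, divided into families
  $\mathcal{O}_{1},\dots,\mathcal{O}_{k_{n}+1}$, such that distinct
  members of one family are more than $2R$ apart.  For each member
  $O$, choose $y_{O}\in O$ and put
  $h_{O}(y)=\max\{0,1-\operatorname{dist}(y,O)/R\}$.  Then
  $h=\sum_{O}h_{O}\ge1$.  At any point, $h_{O}$ is nonzero for at most
  one $O$ in each family.

  Let $\nu_{n}(y)$ give mass $h_{O}(y)/h(y)$ to the vertex
  $(i,yy_{O}^{-1})$ for each $i$ and each $O\in\mathcal{O}_{i}$.  When
  this mass is nonzero, $yy_{O}^{-1}$ lies in a fixed finite set
  $S_{n}$.  The vectors $\nu_{n}(ty)$ and $t\nu_{n}(y)$ use the same
  vertex for each $O$.  Hence for $t\in F_{n}$,
  \begin{equation*}
    \|\nu_{n}(ty)-t\nu_{n}(y)\|_{1}
    \le2\sum_{O}|h_{O}(ty)-h_{O}(y)|\le\frac{4(k_{n}+1)}{R}.
  \end{equation*}
  This is at most $\epsilon_{n}$ when $R$ is large.

  Let $E_{n}$ be the compact set of points of $E$ supported in
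  $\{1,\dots,k_{n}+1\}\times S_{n}$.  Let $Q$ act on
  $\prod_{n}E_{n}^{Q}$ by $(tz)_{n}(y)=z_{n}(yt)$, and put
  $\mu_{n}(z)=z_{n}(e)$.  Then \eqref{eq-mu} holds on the orbit of the
  point $(\nu_{n})_{n}$, and hence on its closure.  Let $Z$ be a
  minimal subset of this closure.  As $Q$ is amenable, $Z$ has an
  invariant probability measure, necessarily of full support.  So
  $C(Z)\rtimes Q$ is separable and nuclear and has a faithful tracial
  state.  It satisfies the UCT by \cite{Tu}.  Every algebra with these
  properties is AF-embeddable by \cite[Theorem~A]{Sch20}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cp}]
  If $p$ and $p'$ are projections with $\|p-p'\|\le1/2$, put
  \begin{equation*}
    y(p,p')=pp'\,(1-p'+p'pp')^{-1/2}.
  \end{equation*}
  This is a partial isometry from $p'$ to $p$.  Since
  $\|p'-p'pp'\|\le1/4$, the binomial series shows that $y(p,p')$ is a
  Lipschitz function of the pair $(p,p')$.  So there is an absolute
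  constant $C$ such that, for every unitary $u$,
  \begin{equation}
    \label{eq-polar}
    \|[u,y(p,p')]\|\le C\max\{\|[u,p]\|,\|[u,p']\|\}.
  \end{equation}

  Let $W$, $q$ and $L_{k}$ be as in Proposition~\ref{prop-key}.  Let
  $F_{1}\subset F_{2}\subset\cdots$ be finite sets with union $Q$, and
  let $k_{n}$ be as in Lemma~\ref{lem-Z}.  Put
  $L'_{n}=L_{k_{n}+k_{n+1}+1}$ and choose integers $m_{n}\ge4L'_{n}$.
  Then choose a decreasing sequence $\epsilon_{n}>0$ with
  $Cm_{n}L'_{n}\epsilon_{n}\le2^{-n}$.  Let $Z$, $S_{n}$ and $\mu_{n}$
  be given by Lemma~\ref{lem-Z}.

  Adding a constant to all colors is an equivariant isometry of $E$
  into itself.  So we may assume instead that $\mu_{n}$ uses the
  colors $i_{n},\dots,i_{n}+k_{n}$, where the $i_{n}$ are so large
  that
  \begin{equation}
    \lab􏰀el{eq-colors}
    i_{n+1}>i_{n}+k_{n}\quad\text{and}\quad
    \alpha_{s}^{-1}(A_{n})\subset A_{i_{n}}\text{ for all $s\in S_{n}$.}
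  \end{equation}
  For $0\le l\le m_{n}$, let
  \begin{equation*}
    \mu_{n,l}=\Bigl(1-\frac{l}{m_{n}}\Bigr)\mu_{n}
    +\frac{l}{m_{n}}\,\mu_{n+1}.
  \end{equation*}
  By the choice of the $i_{n}$, this map takes values in  $E^{(k_{n}+k_{n+1}+1)}$, and $A_{n}\subset A_{\sigma}$ whenever
  $\sigma$ is the support of one of its values.  It also satisfies the
  estimate in \eqref{eq-mu} for $t\in F_{n}$.

  Let $\NN=(C(Z)\rtimes Q)\otimes\LL$.  This algebra is AF-embeddable,
  and it contains $C(Z,\LL)$.  If $u_{t}$ and $w_{t}$ are the
  canonical unitaries of $A\rtimes_{\alpha}Q$ and $C(Z)\rtimes Q$,
  then
  \begin{equation*}
    \Pi(a)=1\otimes\Phi(a)\quad\text{and}\quad
    \Pi(u_{t})=w_{t}\otimes U_{t}
  \end{equation*}
  define a homomorphism $\Pi$ from $A\rtimes_{\alpha}Q$ to the
  multiplier algebra of $\NN$.  Consider the projections
  $p_{n,l}=q\circ\mu_{n,l}$ in $C(Z,\LL)$.  By
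  Proposition~\ref{prop-key}, they commute with $\Pi(A_{n})$, and
  $\|p_{n,l}-p_{n,l+1}\|\le2L'_{n}/m_{n}\le1/2$.  Moreover, for
  $t\in F_{n}$,
  \begin{equation*}
    \|[\Pi(u_{t}),p_{n,l}]\|=\sup_{z\in Z}
    \bigl\|q(t\mu_{n,l}(z))-q(\mu_{n,l}(tz))\bigr\|
    \le L'_{n}\epsilon_{n}.
  \end{equation*}
  Put $p_{n}=q\circ\mu_{n}$ and
  \begin{equation*}
    y_{n}=y(p_{n,0},p_{n,1})\,y(p_{n,1},p_{n,2})\cdots
    y(p_{n,m_{n}-1},p_{n,m_{n}}).
  \end{equation*}
  Then $y_{n}\in C(Z,\LL)$ is a partial isometry from $p_{n+1}$ to
  $p_{n}$ which commutes with $\Pi(A_{n})$.  By \eqref{eq-polar}, we
  have $\|[\Pi(u_{t}),y_{n}]\|\le2^{-n}$ for $t\in F_{n}$.  Therefore
  \begin{equation}
    \label{eq-sum}
    \sum_{n}\|[\Pi(b),y_{n}]\|<\infty
  \end{equation}
  for every $b$ in the dense $*$-subalgebra spanned by the elements
  $au_{t}$ with $a\in A_{\infty}$.

  Let $Y_{n}=y_{1}\cdots y_{n-1}$, a partial isometry from $p_{n}$ to
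  $p_{1}$, and define $\psi_{n}(b)=Y_{n}\Pi(b)Y_{n}^{*}\in\NN$.  Then
  $\|\psi_{n+1}(b)-\psi_{n}(b)\|\le\|[\Pi(b),y_{n}]\|$.  By
  \eqref{eq-sum}, the contractions $\psi_{n}$ converge pointwise to a
  $*$-preserving linear map $\psi:A\rtimes_{\alpha}Q\to\NN$.  Since
  $p_{n}=y_{n}y_{n}^{*}$ commutes asymptotically with each $\Pi(b)$,
  the map $\psi$ is multiplicative.

  If $a\in A_{n}$, then $\|\psi_{m}(a)\|=\|p_{m}\Pi(a)\|=\|a\|$ for
  all $m\ge n$, by Proposition~\ref{prop-key}(c).  So $\psi$ is
  isometric on $A$.  Let $\mathcal{E}$ and $\mathcal{E}'$ be the
  canonical conditional expectations of $A\rtimes_{\alpha}Q$ onto $A$
  and of $\NN$ onto $C(Z,\LL)$.  Because
  $\psi_{n}(au_{t})\in C(Z,\LL)(w_{t}\otimes1)$, we have
  $\mathcal{E}'\circ\psi=\psi\circ\mathcal{E}$.  As $Q$ is amenable,
  $\mathcal{E}$ is faithful.  Hence $\psi$ is injective, and (a)
  follows.
\end{proof}

\begin{remark}
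  For $Q=\Z^{d}$, the covers in Lemma~\ref{lem-Z} can be chosen
  periodic.  Then $Z$ can be taken to be a product of odometers, so
  that $C(Z)\rtimes\Z^{d}$ is a tensor product of Bunce--Deddens
  algebras.  These are AF-embeddable by \cite{Pim}.  Thus the case of
  $\Z^{d}$ does not depend on \cite{Tu}, \cite{TWW} or \cite{Sch20}.
\end{remark}

Every action on a commutative AF-algebra preserves the locally
constant functions of compact support, and so is ultramatricial.  We
obtain the promised extension of Pimsner's theorem.

\begin{cor}
  \label{cor-cantor}
  Let an admissible group $Q$ act on a second countable, locally
  compact, totally disconnected Hausdorff space $X$.  Then
  $C_{0}(X)\rtimes Q$ is AF-embeddable if and only if it is
  quasidiagonal, and if and only if it is stably finite.  This happens
  exactly when every nonnegative function of the form
  \begin{equation*}
    \sum_{i=1}^{m}(f_{i}-f_{i}\circ t_{i}),
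    \qquad f_{i}\in C_{c}(X,\Z),\quad t_{i}\in Q,
  \end{equation*}
  is zero.  It suffices to take the $t_{i}$ from a generating set of
  $Q$.
\end{cor}

\section{Cocycles}
\label{sec:cocycles}

For a subset $K$ of a groupoid $G$, let $\gen K$ be the subgroupoid
that it generates.  For $x\in\go$, let $Kx=K\cap s^{-1}(x)$.

\begin{definition}
  We say that $G$ is \emph{locally finite} if
  $\sup_{x}|\gen Kx|<\infty$ for every compact set $K\subset G$.
\end{definition}

It is enough to test compact open sets $K$ with $K=K^{-1}\supset s(K)$.
For such $K$, the sets $K^{n}x$ increase strictly until they become
constant.  So the bound holds if and only if $\gen K=K^{n}$ for some
$n$.  It follows that $G$ is locally finite exactly when it is an
increasing union of compact open subgroupoids.  The principal locally
finite groupoids are the AF groupoids.  Local finiteness clearly
passes to reductions to locally closed sets.

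\begin{lemma}
  \label{lem-perm}
  Each of the following implies that $G$ is locally finite.
  \begin{enumerate}
  \item There is an open set $U\subset\go$ meeting every orbit such
    that $G|_{U}$ is locally finite.
  \item There is an open invariant set $U$ such that $G|_{U}$ and
    $G|_{\go\setminus U}$ are locally finite.
  \item The unit space is covered by open invariant sets $U_{i}$ such
    that each $G|_{U_{i}}$ is locally finite.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $K$ be compact and open with $K=K^{-1}\supset s(K)$.

  (a) Choose a compact set $N\subset G$ with $r(N)\subset U$ and
  $s(N)\supset s(K)$.  Then $K'=NKN^{-1}$ is a compact subset of
  $G|_{U}$, and $\gen K\subset N^{-1}\gen{K'}N$.  So $\gen K$ lies in
  a compact set, and its fibers have bounded cardinality.

  (b) Choose $n$ such that $K^{n+1}x=K^{n}x$ for all $x\notin U$.
  Then $L=s(K^{n+1}\setminus K^{n})$ is a compact subset of $U$.  Fix
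  $x\in\go$.  If the $\gen K$-orbit of $x$ contains a point
  $y\notin L$, then $|\gen Kx|=|\gen Ky|=|K^{n}y|$.  Otherwise
  $\gen Kx=\gen{K'}x$, where $K'=K\cap G|_{L}$ is a compact subset of
  $G|_{U}$.  In both cases the cardinality is bounded independently of
  $x$.

  (c) A compact set meets only the reduction to a finite union of the
  $U_{i}$.  For finite unions, use (b) and induction.
\end{proof}

\begin{lemma}
  \label{lem-stein}
  If $G$ is locally finite, then the convolution algebra $\C[G]$ of
  locally constant functions of compact support is an increasing union
  of a sequence of finite-dimensional $*$-subalgebras.
\end{lemma}

\begin{proof}
  The algebra has countable dimension.  So it suffices to show that a
  finite subset $\mathcal{F}$ generates a finite-dimensional
  $*$-algebra.  The functions in $\mathcal{F}$ are supported in a
  compact open subgroupoid $H$.  In the regular representation on
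  $\ell^{2}(Hx)$, a function $f$ acts by the matrix
  $(f(\eta\zeta^{-1}))_{\eta,\zeta\in Hx}$.  The map $s:H\to H^{(0)}$
  is a finite covering.  In a local trivialization, these matrices are
  locally constant in $x$.  By compactness, the regular
  representations of the $*$-algebra generated by $\mathcal{F}$ fall
  into finitely many equivalence classes.  They are finite-dimensional
  and jointly faithful, which proves the lemma.
\end{proof}

Let $c:G\to Q$ be a continuous cocycle, that is, a continuous
homomorphism into a countable discrete group.  As in
\cite[\S4]{RW}, the skew product is
\begin{equation*}
  G(c)=\set{(a,\gamma,b)\in Q\times G\times Q:b=ac(\gamma)}.
\end{equation*}
Its unit space is $\go\times Q$, and $(a,\gamma,b)$ has range
$(r(\gamma),a)$ and source $(s(\gamma),b)$.  The group $Q$ acts by
automorphisms via $t(a,\gamma,b)=(ta,\gamma,tb)$.  The next result and
its proof are modeled on \cite[Theorem~4.2]{RW}.

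\begin{prop}
  \label{prop-skew}
  If $c^{-1}(e)$ is locally finite, then so is $G(c)$.
\end{prop}

\begin{proof}
  Let $Y$ be the saturation of $\go\times\{e\}$.  It is open and
  invariant.  The reduction of $G(c)$ to $\go\times\{e\}$ is
  $c^{-1}(e)$, so $G(c)|_{Y}$ is locally finite by
  Lemma~\ref{lem-perm}(a).  The translates $tY$ cover $\go\times Q$,
  and Lemma~\ref{lem-perm}(c) applies.
\end{proof}

Recall that $H_{0}(G)$ is the quotient of $C_{c}(\go,\Z)$ by the
subgroup generated by the functions $1_{s(N)}-1_{r(N)}$, where $N$ is
a compact open bisection.

\begin{thm}
  \label{thm-cocycle}
  Let $G$ be a second countable Hausdorff ample groupoid.  Let
  $c:G\to Q$ be a continuous cocycle into an admissible group such
  that $c^{-1}(e)$ is locally finite.  The following are equivalent.
  \begin{enumerate}
  \item $\cs(G)$ is AF-embeddable.
  \item $\cs(G)$ is quasidiagonal.
  \item $\cs(G)$ is stably finite.
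  \end{enumerate}
  If $c^{-1}(e)$ is principal, they are also equivalent to the
  following.
  \begin{enumerate}
    \setcounter{enumi}{3}
  \item Every nonzero nonnegative function in $C_{c}(\go,\Z)$ has a
    nonzero class in $H_{0}(G)$.
  \end{enumerate}
\end{thm}

The groupoid $G$ is amenable by \cite[Corollary~4.5]{RW}, so there is
no distinction here between the full and reduced algebras.

\begin{proof}
  Let $A=\cs(G(c))$, with the induced action $\alpha$ of $Q$.  The
  subalgebra $\C[G(c)]$ is dense and invariant.  By
  Proposition~\ref{prop-skew} and Lemma~\ref{lem-stein}, $A$ is AF and
  $\alpha$ is ultramatricial.  The semidirect product of $G(c)$ by $Q$
  is isomorphic to the product of $G$ with the pair groupoid
  $Q\times Q$.  Hence
  \begin{equation*}
    A\rtimes_{\alpha}Q\cong\cs(G)\otimes\K(\ell^{2}(Q));
  \end{equation*}
  see \cite{KQR}.  Properties (a), (b) and (c) are invariant under
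  stable isomorphism.  So their equivalence follows from
  Theorem~\ref{thm-cp}.

  There is a homomorphism $H_{0}(G)\to K_{0}(\cs(G))$ sending the
  class of $1_{U}$ to $[1_{U}]$ for compact open $U\subset\go$.  It
  takes a nonzero nonnegative function to the class of a nonzero
  projection.  Thus (c) implies (d).

  Finally, assume (d) and that $c^{-1}(e)$ is principal.  Then $G(c)$
  is principal, and so is an AF groupoid.  Hence
  $K_{0}(A)=H_{0}(G(c))$, and the positive cone consists of the
  classes of nonnegative functions \cite[\S5]{FKPS}.  For
  $f\in C_{c}(\go\times Q,\Z)$, put $\bar f(x)=\sum_{a}f(x,a)$.  Every
  compact open bisection of $G(c)$ is a finite disjoint union of
  bisections that project homeomorphically onto bisections of $G$.  So
  $f\mapsto\bar f$ induces a homomorphism $K_{0}(A)\to H_{0}(G)$.  It
  is $Q$-invariant, and therefore kills $H_{\alpha}$.  If $f\ge0$ and
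  $[f]\in H_{\alpha}$, then $\bar f=0$ by (d), and so $f=0$.  Thus
  $H_{\alpha}\cap K_{0}(A)^{+}=\{0\}$, and Theorem~\ref{thm-cp} gives
  (a).
\end{proof}

\section{Application to Semigroup Actions}
\label{sec:semigroup}

We use the framework of \cite[\S5]{RW}.  Let $P$ be a subsemigroup of
a countable group $Q$ with $e\in P$.  Write $m\le n$ if $n\in mP$.  A
locally compact semigroup action $(X,P,T)$ assigns to each $m\in P$ a
local homeomorphism $x\mapsto x\cdot m$ between open subsets $U(m)$
and $V(m)$ of a locally compact Hausdorff space $X$.  The element $e$
acts as the identity of $X$.  One has $x\in U(mn)$ if and only if
$x\in U(m)$ and $x\cdot m\in U(n)$, and then
$x\cdot(mn)=(x\cdot m)\cdot n$.

Call a set $F\subset P$ \emph{action-directed} if it contains $e$ and
every nonempty intersection $U(m)\cap U(n)$ with $m,n\in F$ equals
$U(p)$ for some $p\in F$ with $m,n\le p$.  The action is
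\emph{directed} if $P$ itself has this property.  In that case
\begin{equation*}
  G(X,P,T)=\set{(x,mn^{-1},y):x\in U(m),\ y\in U(n),\
    x\cdot m=y\cdot n}
\end{equation*}
is a Hausdorff \'etale groupoid, and $c(x,t,y)=t$ is a continuous
cocycle.

We need two further facts from \cite{RW}.  The sets
$R_{m}=\set{(x,e,y):x\cdot m=y\cdot m}$ are open in $G(X,P,T)$ and
carry the product topology \cite[Lemma~5.11]{RW}.  Every finite set of
elements of $P$ with nonempty domains lies in a finite action-directed
set \cite[proof of Theorem~5.13]{RW}.

\begin{thm}
  \label{thm-semigroup}
  Let $(X,P,T)$ be a directed locally compact semigroup action.
  Assume that $X$ is second countable and totally disconnected, and
  that $P$ is a subsemigroup of an admissible group.  Then conditions
  \textnormal{(a)--(d)} of Theorem~\ref{thm-cocycle} are equivalent
  for $G(X,P,T)$.
\end{thm}

\begin{proof}
  The kernel $c^{-1}(e)=\bigcup_{m}R_{m}$ is principal, and we must
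  show that it is locally finite.  Each $R_{m}$ is locally finite,
  because its reduction to a compact subset of $U(m)$ is compact.
  Every compact subset of the kernel lies in
  $R_{F}=\bigcup_{m\in F}R_{m}$ for some finite action-directed $F$.
  So it suffices to treat $R_{F}$.

  For $x\in X$, let $F(x)=\set{m\in F:x\in U(m)}$.  This set is finite
  and directed, so it has an element $m(x)$ that dominates all the
  others.  We choose $m(x)$ to depend only on $F(x)$.  Suppose that
  $(x,e,y)\in R_{m}$ with $m\in F$, and write $m(x)=mn$.  Then
  $y\cdot m=x\cdot m\in U(n)$, so $y\in U(m(x))$ and
  $(x,e,y)\in R_{m(x)}$.  It follows that $F(x)\subset F(y)$, and by
  symmetry $F(x)=F(y)$.  In particular, $R_{F}$ is an open
  subgroupoid.

  The sets $X_{l}=\set{x:|F(x)|\ge l}$ are thus open and
  $R_{F}$-invariant, and they decrease from $X$ to the empty set.
  Each $X_{l}\setminus X_{l+1}$ is a finite union of relatively open
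  invariant sets on which $F(x)$ is constant.  On each of these,
  $R_{F}$ is a reduction of a single $R_{m}$.  Hence $R_{F}$ is
  locally finite by parts (b) and (c) of Lemma~\ref{lem-perm}.
\end{proof}

\section{Application to Higher Rank Graphs}
\label{sec:graphs}

Let $\Lambda$ be a countable finitely aligned $k$-graph.  Its boundary
path space is second countable, locally compact, Hausdorff and totally
disconnected.  The shifts define a locally compact action of $\N^{k}$
on it, in which $U(m)$ is the set of paths of degree at least $m$.
This action is directed, since $U(m)\cap U(n)=U(m\vee n)$.  Its
groupoid $G_{\Lambda}$ is the boundary path groupoid, and
$\cs(\Lambda)\cong\cs(G_{\Lambda})$ \cite{KP,FMY,Yee}.

When $\Lambda$ is row-finite with no sources, let $N_{1},\dots,N_{k}$
be its coordinate matrices, so that $N_{i}(v,w)=|v\Lambda^{e_{i}}w|$.
We write $\Z\Lambda^{0}$ and $\N\Lambda^{0}$ for the finitely
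supported integer-valued and nonnegative integer-valued functions on
the vertices.

\begin{cor}
  \label{cor-graph}
  Let $\Lambda$ be a countable finitely aligned $k$-graph.  Then
  $\cs(\Lambda)$ is AF-embeddable if and only if it is quasidiagonal,
  and if and only if it is stably finite.  If $\Lambda$ is row-finite
  with no sources, this happens exactly when
  \begin{equation}
    \label{eq-matrix}
    \Bigl(\sum_{i=1}^{k}(1-N_{i}^{t})\,\Z\Lambda^{0}\Bigr)
    \cap\N\Lambda^{0}=\{0\}.
  \end{equation}
\end{cor}

\begin{proof}
  The first assertion is a case of Theorem~\ref{thm-semigroup}.
  Suppose that $\Lambda$ is row-finite with no sources.  The unit
  space of $G_{\Lambda}$ is then $\Lambda^{\infty}$, and every
  cylinder set $Z(\lambda)$ is nonempty.  The group
  $C_{c}(\Lambda^{\infty},\Z)$ is generated by the functions
  $1_{Z(\lambda)}$, subject to the relations
  \begin{equation*}
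    1_{Z(\lambda)}=\sum_{\mu\in s(\lambda)\Lambda^{e_{i}}}
    1_{Z(\lambda\mu)}\qquad(1\le i\le k).
  \end{equation*}
  Every compact open bisection is a finite disjoint union of basic
  bisections from $Z(\mu)$ to $Z(\lambda)$ with $s(\mu)=s(\lambda)$.
  So passing to $H_{0}(G_{\Lambda})$ amounts to identifying each
  $1_{Z(\lambda)}$ with $1_{Z(s(\lambda))}$.  This gives the
  well-known isomorphism
  \begin{equation*}
    H_{0}(G_{\Lambda})\cong\Z\Lambda^{0}\Big/
    \sum_{i=1}^{k}(1-N_{i}^{t})\,\Z\Lambda^{0}
  \end{equation*}
  of \cite{FKPS}.  The nonzero nonnegative functions are the nonempty
  sums of the $1_{Z(\lambda)}$.  Their classes correspond to the
  classes of the nonzero elements of $\N\Lambda^{0}$.  Therefore
  \eqref{eq-matrix} is condition (d) of Theorem~\ref{thm-cocycle}.
\end{proof}

\begin{remark}
  (a) Condition \eqref{eq-matrix} is the one introduced in \cite{CHS}.
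  There it is shown to characterize quasidiagonality for cofinal
  $k$-graphs, and AF-embeddability for cofinal $2$-graphs.  The new
  cases in Corollaries~\ref{cor-cantor} and~\ref{cor-graph} are among
  those with no faithful trace.

  (b) Our argument has two limitations.  The algebras $C_{\sigma}$ in
  Proposition~\ref{prop-key} are finite-dimensional because the action
  is ultramatricial.  So we do not settle Voiculescu's problem for
  spaces of positive dimension, or for arbitrary actions of $\Z^{d}$
  on AF-algebras.  Also, the constants $L_{k}$ may grow with $k$,
  which is why we assume finite asymptotic dimension.  We do not know
  whether Theorem~\ref{thm-cp} holds for all countable amenable
  groups.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BeD} G.~Bell and A.~Dranishnikov, \emph{Asymptotic
    dimension}, Topology Appl. \textbf{155} (2008), 1265--1296.

\bibitem{BK} B.~Blackadar and E.~Kirchberg, \emph{Generalized
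    inductive limits of finite-dimensional \cs-algebras}, Math. Ann.
  \textbf{307} (1997), 343--380.

\bibitem{Bro} N.~P. Brown, \emph{AF embeddability of crossed products
    of AF algebras by the integers}, J. Funct. Anal. \textbf{160}
  (1998), 150--175.

\bibitem{BrD} N.~P. Brown and M.~Dadarlat, \emph{Extensions of
    quasidiagonal \cs-algebras and $K$-theory}, Adv. Stud. Pure Math.
  \textbf{38} (2004), 65--84.

\bibitem{ChS} J.~Cheeger and J.~Simons, \emph{Differential characters
    and geometric invariants}, Lecture Notes in Math., vol.~1167,
  Springer, 1985, pp.~50--80.

\bibitem{CHS} L.~O. Clark, A.~an Huef and A.~Sims,
  \emph{AF-embeddability of $2$-graph algebras and quasidiagonality of
    $k$-graph algebras}, J. Funct. Anal. \textbf{271} (2016),
  958--991.

\bibitem{Con} A.~Connes, \emph{Non-commutative differential geometry},
  Publ. Math. IH\'ES \textbf{62} (1985), 41--144.

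\bibitem{DE} M.~Dadarlat and S.~Eilers, \emph{On the classification of
    nuclear \cs-algebras}, Proc. London Math. Soc. (3) \textbf{85}
  (2002), 168--210.

\bibitem{Dav} K.~R. Davidson, \emph{\cs-algebras by example}, Fields
  Institute Monographs, vol.~6, Amer. Math. Soc., 1996.

\bibitem{EHS} E.~G. Effros, D.~E. Handelman and C.-L. Shen,
  \emph{Dimension groups and their affine representations}, Amer. J.
  Math. \textbf{102} (1980), 385--407.

\bibitem{FKPS} C.~Farsi, A.~Kumjian, D.~Pask and A.~Sims, \emph{Ample
    groupoids: equivalence, homology, and Matui's HK conjecture},
  M\"unster J. Math. \textbf{12} (2019), 411--451.

\bibitem{FMY} C.~Farthing, P.~S. Muhly and T.~Yeend, \emph{Higher-rank
    graph \cs-algebras: an inverse semigroup and groupoid approach},
  Semigroup Forum \textbf{71} (2005), 159--187.

\bibitem{Gab} J.~Gabe, \emph{Traceless AF embeddings and unsuspended
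    $E$-theory}, Geom. Funct. Anal. \textbf{30} (2020), 323--333.

\bibitem{GWY} E.~Guentner, R.~Willett and G.~Yu, \emph{Dynamic
    asymptotic dimension: relation to dynamics, topology, coarse
    geometry, and \cs-algebras}, Math. Ann. \textbf{367} (2017),
  785--829.

\bibitem{aHW} A.~an Huef and D.~P. Williams, \emph{Nuclear dimension
    of groupoid \cs-algebras with large abelian isotropy, with
    applications to \cs-algebras of directed graphs and twists},
  arXiv:2412.10241.

\bibitem{IM} M.~Izumi and H.~Matui, \emph{Poly-$\Z$ group actions on
    Kirchberg algebras I}, Int. Math. Res. Not. (2021), 12077--12154.

\bibitem{KQR} S.~Kaliszewski, J.~Quigg and I.~Raeburn, \emph{Skew
    products and crossed products by coactions}, J. Operator Theory
  \textbf{46} (2001), 411--433.

\bibitem{KP} A.~Kumjian and D.~Pask, \emph{Higher rank graph
    \cs-algebras}, New York J. Math. \textbf{6} (2000), 1--20.

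\bibitem{Lin} H.~Lin, \emph{AF-embeddings of the crossed products of
    AH-algebras by finitely generated abelian groups}, Int. Math. Res.
  Pap. (2008), rpn007.

\bibitem{Pas} D.~Pask, \emph{Nuclear dimension, pure infiniteness and
    real rank for higher rank graph \cs-algebras}, arXiv:2607.27691.

\bibitem{Pim} M.~V. Pimsner, \emph{Embedding some transformation group
    \cs-algebras into AF-algebras}, Ergodic Theory Dynam. Systems
  \textbf{3} (1983), 613--626.

\bibitem{Rai} T.~Rainone, \emph{MF actions and $K$-theoretic
    dynamics}, J. Funct. Anal. \textbf{267} (2014), 542--578.

\bibitem{RS} T.~Rainone and A.~Sims, \emph{A dichotomy for groupoid
    \cs-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020),
  521--563.

\bibitem{RW} J.~N. Renault and D.~P. Williams, \emph{Amenability of
    groupoids arising from partial semigroup actions and topological
    higher rank graphs}, Trans. Amer. Math. Soc. \textbf{369} (2017),
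  2255--2283.

\bibitem{Sch15} C.~Schafhauser, \emph{AF-embeddings of graph
    \cs-algebras}, J. Operator Theory \textbf{74} (2015), 177--182.

\bibitem{Sch20} C.~Schafhauser, \emph{Subalgebras of simple
    AF-algebras}, Ann. of Math. (2) \textbf{192} (2020), 309--352.

\bibitem{Spi} J.~S. Spielberg, \emph{Embedding \cs-algebra extensions
    into AF algebras}, J. Funct. Anal. \textbf{81} (1988), 325--344.

\bibitem{TWW} A.~Tikuisis, S.~White and W.~Winter,
  \emph{Quasidiagonality of nuclear \cs-algebras}, Ann. of Math. (2)
  \textbf{185} (2017), 229--284.

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les
    feuilletages moyennables}, $K$-Theory \textbf{17} (1999),
  215--264.

\bibitem{Voi} D.~Voiculescu, \emph{Around quasidiagonal operators},
  Integral Equations Operator Theory \textbf{17} (1993), 137--149.

\bibitem{Yee} T.~Yeend, \emph{Groupoid models for the \cs-algebras of
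    topological higher-rank graphs}, J. Operator Theory \textbf{57}
  (2007), 95--120.

\end{thebibliography}

\end{document}
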